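\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Non-self-dual solutions of the self-dual Chern--Simons--Higgs model in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the static Chern--Simons--Higgs equations at the self-dual coupling have smooth finite-energy solutions on $\R^2$ which are neither self-dual nor anti-self-dual. Hence Taubes' theorem on the equivalence of the first and second order equations does not extend to this model. The solutions are of non-topological type. We find them by reading the Euler--Lagrange equations as a linear adjoint equation for the residual of the first order system.
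\end{abstract}

\section{Introduction}
Let $\phi:\R^2\to\mathbb C$, $A:\R^2\to\R^2$ and $a:\R^2\to\R$. Put
\[
D=\nabla-iA,\quad F=\partial_1A_2-\partial_2A_1,\quad j=\im(\bar\phi D\phi),\quad u=|\phi|^2,\quad w=1-u .
\]
Consider the static equations of the relativistic Chern--Simons--Higgs model of Hong--Kim--Pac \cite{HKP} and Jackiw--Weinberg \cite{JW}:
\begin{equation}\label{EL}
\begin{cases}
(D_1^2+D_2^2)\phi=\frac14\big(w(1-3u)-a^2\big)\phi,\\
F=\frac12ua,\\
\partial_1a=-2j_2,\qquad \partial_2a=2j_1 .
\end{cases}
\end{equation}
Here $a/2$ is the electric potential, and the physical constants have been removed by scaling. The energy is
\[
E=\int_{\R^2}\Big(|D\phi|^2+\tfrac14ua^2+\tfrac14uw^2\Big).
\]
Set $D_\pm=D_1\pm iD_2$. The second equation in \eqref{EL} and an integration by parts give
\[
E=J_\pm\pm\int_{\R^2}F,\qquad J_\pm:=\int_{\R^2}\Big(|D_\pm\phi|^2+\tfrac14u(a\mp w)^2\Big).
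\]
Thus $J_\pm\geq0$, with equality exactly when
\begin{equation}\label{SD}
D_\pm\phi=0,\qquad F=\pm\tfrac12u(1-u).
\end{equation}
These are the self-dual and anti-self-dual equations. Two questions arise:
\begin{itemize}
\item[{\bf(a)}] Does \eqref{SD} have nontrivial solutions of finite energy?
\item[{\bf(b)}] Does every finite-energy solution of \eqref{EL} satisfy $J_+=0$ or $J_-=0$?
\end{itemize}

The answer to {\bf(a)} is positive, both for topological solutions ($u\to1$ at infinity) \cite{Wa} and for non-topological ones ($u\to0$) \cite{SY,CI,CKL}. For the abelian Higgs model, the analogue of {\bf(b)} was answered positively by Taubes \cite{T1}. For Yang--Mills--Higgs and Yang--Mills fields the answer is negative \cite{T2,SSU}. For \eqref{EL}, question {\bf(b)} is recorded as open in Dunne's lectures \cite[Section 4.2]{Du}, and we know of no later answer. Solutions of the second order equations have been constructed on bounded domains \cite{HK}, and with radial symmetry for general couplings \cite{CGSY}. These results do not decide {\bf(b)}.

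Our starting point is an idea of Poliakovsky \cite{Po}, who treated the corresponding question for functionals of Brezis--Ekeland type. At a critical point, the residual of the first order equation solves the adjoint linearized equation. So the residual vanishes whenever this linear equation has only the trivial solution. We use the idea as follows.
\begin{itemize}
\item The residuals of the two systems \eqref{SD} solve the same adjoint equation. Hence so does every linear combination of them.
\item Certain explicit one-dimensional solutions of \eqref{EL} are not self-dual, but annihilate such a combination. Their linear theory therefore reduces to the adjoint equation.
\item We choose three of these solutions for which the adjoint equation is uniquely solvable at every relevant nonzero frequency but one. The exceptional frequency makes it possible to bend them into concentric rings.
\end{itemize}

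Our main result answers question {\bf(b)} in the negative.

\begin{theorem}\label{main}
For every $\delta_0>0$ there exists $n_0$ such that, for each integer $n\geq n_0$, system \eqref{EL} has a smooth solution on $\R^2$ with the following properties.
\begin{itemize}
\item[{\bf(1)}] It is invariant under rotation by $2\pi/n$. The function $a$ is bounded and $|\phi|+|D\phi|$ decays exponentially. In particular $E<\infty$.
\item[{\bf(2)}] $J_+>0$ and $J_->0$, so it solves \eqref{SD} for neither sign.
\item[{\bf(3)}] $|D_+\phi|+|a-w|<\delta_0$ on $\R^2$.
\end{itemize}
The energies tend to infinity with $n$, so infinitely many of these solutions are inequivalent.
\end{theorem}

\begin{remark}
By {\bf(3)}, uniform smallness of the residual does not force it to vanish. Our solutions are non-topological. We do not decide {\bf(b)} under the additional condition $u\to1$ at infinity.
\end{remark}

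To explain the construction, we describe the three rings. The first is a wall, bounding a large disc in which $u\approx1$. It has positive tension and tends to shrink. The other two are bands on which $u$ is small. They have negative tension and tend to expand. We make the total tension zero, and then need neighboring rings to attract each other. The wall does attract the middle band (Lemma \ref{wall}). The outer band carries a nontrivial solution of the adjoint equation, so it can be rippled. The second harmonic of the ripple interacts with the tail of the middle band and supplies the missing force (Lemma \ref{harm}).

The wall and the bands are Lorentz boosts of known self-dual solutions \cite{JLW,KLL}. The adjoint equation is the fermion equation of the supersymmetric model \cite{LLW}. The gluing in Section \ref{glue} is a Lyapunov--Schmidt reduction. It borrows the use of balancing identities from Kapouleas \cite{Ka}, and the use of the order of symmetry as a large parameter from Wei and Yan \cite{WY}.

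\section{Notations and preliminaries}
\begin{itemize}
\item We write $\partial_\pm=\partial_1\pm i\partial_2$, $h=a-w$ and $k=-a-w$. Thus $hk=w^2-a^2$ and $h+k=2u-2$.
\item We also work on a cylinder. There $(x_1,x_2)=(y,x)$, and the fields are $2\pi$-periodic in $X=\lambda x$, where $\lambda>0$.
\item On the plane we use polar coordinates $(r,\vartheta)$ and put $X=n\vartheta$. There $A_y,A_x$ denote the radial and angular components of $A$. In both settings $\langle\cdot\rangle$ is the mean over $X$.
\item A field is a quadruple $\Phi=(\phi,A,a,e)$, where $e$ is an auxiliary real function. A variation is written $W=(\dot\phi,\dot A,\dot a,\dot e)$, and a dot denotes the induced variation of any quantity.
\item All fields and variations are \emph{symmetric}. This means that they are $2\pi$-periodic in $X$, that $\phi(-X)=\overline{\phi(X)}$, that $a,A_x$ are even in $X$, and that $e,A_y$ are odd. The Fourier coefficients of $\phi$ are then real.
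\item A variation has \emph{mode} $m\geq0$ if it involves only $e^{\pm imX}$.
\end{itemize}

To obtain a determined elliptic system we put
\[
\cF(\Phi)=\begin{pmatrix}
\Delta\phi-2iA\cdot\nabla\phi-|A|^2\phi-\frac14\big(w(1-3u)-a^2\big)\phi\\[1mm]
\partial_-(A_1+iA_2)-\frac i2ua\\[1mm]
\partial_+(a+ie)-2i(j_1+ij_2)
\end{pmatrix}.
\]
A right-hand side $(V\phi,0,0)$ is abbreviated to $V\phi$.

\begin{lemma}\label{poh}
Let $\cF(\Phi)=V\phi$ with $V$ real. Then $e$ is harmonic. If $e=0$, then \eqref{EL} holds with $V\phi$ added to the right side of its first equation. In that case, on the plane, the function
\[
P(r)=r^2\big\langle|D_y\phi|^2-|D_x\phi|^2-\tfrac14uhk\big\rangle
\]
satisfies
\begin{equation}\label{pohid}
P'=-\tfrac r2\langle uhk\rangle+r^2\langle V\partial_ru\rangle .
\end{equation}
\end{lemma}
\begin{proof}
The second row says that $\Div A=0$ and $F=ua/2$. By the first row, $(D_1^2+D_2^2)\phi$ is then a real multiple of $\phi$, so $\Div j=0$. The third row gives $\Delta e=2\Div j=0$. If $e=0$, consider
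\[
\Pi_{il}=2\re(\overline{D_i\phi}D_l\phi)-\delta_{il}\big(|D\phi|^2+\tfrac14uhk\big).
\]
Its trace is $-\frac12uhk$. The equations and $[D_1,D_2]=-iF$ give $\partial_i\Pi_{il}=V\partial_lu$. Integrating $\partial_i(x_l\Pi_{il})$ over a disc yields \eqref{pohid}.
\end{proof}

On the cylinder, a symmetric field independent of $X$ has the form $\phi=f(y)$, $A=(0,-b(y)/2)$, $a=a(y)$, $e=0$. For such fields $\cF(\Phi)=V\phi$ reads
\begin{equation}\label{ode}
f''=\tfrac14\big(w(1-3u)+b^2-a^2\big)f+Vf,\qquad a'=-ub,\qquad b'=-ua .
\end{equation}

\begin{definition}
The \emph{band} of slope $s\in(0,1)$ and the \emph{wall} (for which $s=1$) are given by $f=\sqrt u$, where respectively
\[
u=\frac{s^2}{1+\sqrt{1-s^2}\cosh sy},\qquad u=\frac1{1+e^y}.
\]
Put $t=u'/u$ and, for a parameter $\theta\neq0$,
\[
a=w\cosh\theta-t\sinh\theta,\qquad b=t\cosh\theta-w\sinh\theta .
\]
We call these fields \emph{profiles}. The \emph{tension} of a profile is $\int_\R uhk\,dy$. We denote by $a^\pm,b^\pm$ the limits at $\pm\infty$, and by $\cL$ the linearization of $\cF$ at the profile.
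\end{definition}

One has $t'=-uw$ and $w^2-t^2=1-s^2=a^2-b^2$. Hence the profiles solve \eqref{ode} with $V=0$. For a band, using $(wt)'=-u(w^2+t^2)$,
\begin{equation}\label{band}
a^\pm=\cosh\theta\pm s\sinh\theta,\quad b^\pm=\mp s\cosh\theta-\sinh\theta,\quad \int uhk=-2s\sinh^2\theta .
\end{equation}
For the wall $t=-w$ and $a=-b=e^\theta w$, so
\begin{equation}\label{walldata}
a^-=b^-=0,\qquad a^+=-b^+=e^\theta,\qquad\int uhk=\tfrac12(1-e^{2\theta}).
\end{equation}

\begin{lemma}\label{zero}
Fix a profile and $Z\in C_c^\infty(\R)$ with $\int Zu'\neq0$. Let $W$ be bounded and of mode $0$, with $\cL W=cZf$ and $\int Z\dot u=0$. For the wall assume $\dot a(0)=0$. For a band assume $\dot a,\dot b\to0$ as $y\to-\infty$. Then $c=0$ and $W=0$.
\end{lemma}
\begin{proof}
By \eqref{ode}, $a^2-b^2$ is constant and
\[
\big(f'^2-\tfrac14u(w^2+b^2-a^2)\big)'=Vu'.
\]
The variation of the bracket vanishes at $\pm\infty$, so $c=0$. The variation of $a^2-b^2$ vanishes at $-\infty$, hence everywhere. So $\dot f$ and $f'$ solve the same scalar equation, and their Wronskian is zero. The condition $\int Z\dot u=0$ gives $\dot f=0$.

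Now $(\dot a\pm\dot b)'=\mp u(\dot a\pm\dot b)$. For a band $u$ is integrable, so $\dot a=\dot b=0$. For the wall, boundedness gives $\dot a+\dot b=0$, and $\dot a(0)=0$ gives the rest.
\end{proof}

We need two standard facts about a linear system $z'=M(y)z$ whose continuous matrix has limits at $\pm\infty$ with no imaginary eigenvalues \cite{Co,Pa}. First, it has an exponential dichotomy on each half-line, and this dichotomy is stable under uniformly small changes of $M$. Second, if the two limits have stable subspaces of the same dimension, then $\frac d{dy}-M:C^1_b\to C_b$ is Fredholm of index zero.

In mode $m\geq1$ the operator $\cL$ is such a system, of dimension eight. At an end where $u\to0$, its exponents are $\pm m\lambda$, each twice, and $\pm\sigma_m,\pm\sigma_{-m}$. Here
\begin{equation}\label{exp}
\sigma_m^2=\big(\tfrac12b+m\lambda\big)^2+\tfrac14(1-a^2)
\end{equation}
is evaluated at that end, and belongs to the coefficient of $e^{imX}$ in $\dot\phi$. At the end where $u\to1$, the exponents are $\pm m\lambda$ and $\pm\sqrt{1+m^2\lambda^2}$, each twice. Thus $\cL$ has index zero in mode $m$ whenever the numbers $\sigma_{\pm m}^2$ are positive.

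\section{The adjoint equation and its properties}

\begin{lemma}\label{adj}
For every solution of \eqref{EL}, the residuals
\[
\Psi_+=\big(\tfrac12h\phi,\;D_+\phi\big),\qquad\Psi_-=\big(D_-\phi,\;\tfrac12k\phi\big)
\]
both solve the linear system
\begin{equation}\label{dirac}
D_+\Psi^1=\alpha\Psi^2,\qquad D_-\Psi^2=\beta\Psi^1,\qquad\text{where }\alpha=u+\tfrac h2,\ \ \beta=u+\tfrac k2 .
\end{equation}
For $\tau\in\R$, the combination $\Psi=\Psi_++\tau\Psi_-$ satisfies
\begin{equation}\label{res}
2\bar\phi\Psi^1=uh+\tau\partial_-k,\qquad2\bar\phi\Psi^2=\partial_+h+\tau uk .
\end{equation}
On a profile, $\Psi=0$ for $\tau=\tanh(\theta/2)$.
\end{lemma}
\begin{proof}
The last line of \eqref{EL} gives $\partial_+h=2\bar\phi D_+\phi$ and $\partial_-k=2\bar\phi D_-\phi$. Since $D_\mp D_\pm=D_1^2+D_2^2\pm F$, the first two lines give
\[
D_-D_+\phi=\tfrac12\beta h\phi,\qquad D_+D_-\phi=\tfrac12\alpha k\phi .
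\]
These identities imply \eqref{dirac} and \eqref{res}. On a profile $\Psi_+=\frac f2(a-w,\,t-b)$ and $\Psi_-=\frac f2(t+b,\,-a-w)$, and the last assertion follows from the half-angle formulas.
\end{proof}

\begin{remark}\label{jets}
Lemmas \ref{poh} and \ref{adj} are obtained by differentiating and combining the equations. They therefore hold order by order for expansions in a parameter.
\end{remark}

Near a profile we always take $\tau=\tanh(\theta/2)$. Since $\Psi$ vanishes on the profile, its variation solves \eqref{dirac} with the unperturbed coefficients. For the coefficient of $e^{imX}$ this is the real system
\begin{equation}\label{Dm}
(\Psi^1)'=B\Psi^1+\alpha\Psi^2,\qquad(\Psi^2)'=-B\Psi^2+\beta\Psi^1,\qquad B=\tfrac12b+m\lambda .
\end{equation}
Its exponents at an end where $u\to0$ are $\pm\sigma_m$.

\begin{lemma}\label{iso}
Let $m\geq1$. The map $W\mapsto\dot\Psi$ is an isomorphism from the bounded mode $m$ solutions of $\cL W=0$ onto the pairs of bounded solutions of \eqref{Dm} with indices $m$ and $-m$.
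\end{lemma}
\begin{proof}
Near a profile we may use the gauge $\phi=f>0$ and eliminate $A=-j/u$. Then \eqref{EL} is equivalent to
\begin{equation}\label{unit}
\Div\frac{\nabla a}u=ua,\qquad\Delta f=\frac14\Big(\frac{|\nabla a|^2}{u^2}+w(1-3u)-a^2\Big)f .
\end{equation}
The mode $m$ solutions of its linearization, with no growth condition, form a space of dimension four. So do the pairs of solutions of \eqref{Dm}. The imaginary parts of \eqref{res} give
\begin{equation}\label{rec}
\tau\partial_x\dot k=-2f\im\dot\Psi^1,\qquad\partial_x\dot h=2f\im\dot\Psi^2 .
\end{equation}
As $\tau\neq0$, the map between the two spaces is injective, hence bijective.

Let $W$ be a bounded mode $m$ solution of $\cL W=0$. Then $\dot e=0$ by Lemma \ref{poh}, and $\dot\Psi$ is bounded. If $\dot\Psi=0$, then $\dot u=\dot a=0$. Hence $\dot\phi=i\chi f$ and $\dot A=\nabla\chi$ with $\chi$ harmonic, and boundedness gives $W=0$.

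Conversely, let $\dot\Psi$ be bounded. By \eqref{rec}, the functions $\dot u,\dot a$ and their gradients are $O(f)$. So in the gauge above $\dot f=O(1)$, $\dot A=O(1/f)$ and $\dot F=O(1)$. There is a bounded divergence-free field of mode $m$ with curl $\dot F$. It equals $\dot A+\nabla\chi$, and comparing the $x$-components gives $\chi=O(1/f)$. Then $(\dot f+i\chi f,\dot A+\nabla\chi,\dot a,0)$ is the required bounded solution.
\end{proof}

The next lemma locates the failure of uniqueness.

\begin{lemma}\label{spec}
Consider a band with $s=2\kappa\lambda$ and $\theta=\lambda^3\Theta$, where $\lambda$ is small and $(\kappa,\Theta)$ is close to $(2,-8)$.
\begin{itemize}
\item[{\bf(i)}] There is a function $\cE(\lambda,\kappa,\Theta)$, smooth up to $\lambda=0$, with
\[
\cE(0,\kappa,\Theta)=\Theta+\tfrac83(\kappa^2-1),
\]
such that \eqref{Dm} with $m=-1$ has a nonzero $L^2$ solution if and only if $\cE=0$. This solution is unique up to a factor.
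\item[{\bf(ii)}] If $2-\kappa\geq\sqrt{17}\,\lambda$, there is no nonzero $L^2$ solution for $m\notin\{0,-1\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Here $u=O(\lambda^2)$ and $h=O(\lambda^4)$, so $k$ and $\beta$ are negative. Put
\[
\rho=-\frac{uk^2}{4\beta},\qquad\Lambda=2\rho+\frac{k^2}4=\Big(1+\frac h2\Big)^2+\frac{(2+h)u^2}{2+h-4u}.
\]
Eliminate $\Psi^1$ and substitute $\Psi^2=\frac12fk\,e^{m\lambda y}\omega$. Since $\Psi_-$ solves \eqref{Dm} with $m=0$, and $\Psi_-^1\Psi_-^2=kk'/4$, we obtain
\[
\big(\rho e^{2m\lambda y}\omega'\big)'=-m\lambda\Lambda'e^{2m\lambda y}\omega .
\]
Let $Y=\lambda y$, $U=u/\lambda^2$ and $\psi=|\beta|^{-1/2}\Psi^2$. The equation says that $\psi$ is annihilated by the Schr\"odinger operator $H_m$ with quadratic form
\[
\int\big((\psi_Y-g\psi)^2-m\lambda^2Q\psi^2\big)dY,
\]
where, uniformly in $Y$,
\[
g=m+\frac{\rho'}{2\lambda\rho}=m+\frac t{2\lambda}+O(\lambda^4),\qquad Q=\frac{\Lambda'}{\lambda^3\rho}=\Theta+2U_Y+O(\lambda^2).
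\]
The coefficients depend smoothly on $(\lambda,\kappa,\Theta)$ in $W^{1,\infty}$. At $\lambda=0$ we have $U=2\kappa^2\sech^2\kappa Y$, so $U_{YY}=4\kappa^2U-3U^2$.

Let $m=\pm1$. Without the term $Q$, the operator is nonnegative and has the simple isolated eigenvalue $0$, with eigenfunction $\sqrt\rho\,e^{mY}$. Hence $H_m$ has exactly one eigenvalue near $0$. Divided by $\lambda^2$, it is a smooth function whose value at $\lambda=0$ is
\[
-m\,\frac{\int(\Theta+2U_Y)Ue^{2mY}}{\int Ue^{2mY}}=-m\Theta+\tfrac83(\kappa^2-1).
\]
For $m=-1$ we call this function $\cE$. For $m=1$ it is close to $16$.

Let $|m|\geq2$ and $\varrho=|m|-\kappa$. From $s^2-t^2=2u-u^2$ we get
\[
(\operatorname{sgn}m)\,g\geq\varrho+U/20-C\lambda^4 .
\]
Expanding $\int(\psi_Y-g\psi+(\operatorname{sgn}m)\varrho\psi)^2\geq0$, we see that the form is at least
\[
\int\Big(\varrho^2+\tfrac1{10}\varrho U-C\varrho\lambda^4-|m|\lambda^2\big(|\Theta|+CU+C\lambda^2\big)\Big)\psi^2 .
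\]
The bracket is positive for small $\lambda$. For $|m|=2$ this uses $\varrho^2\geq17\lambda^2$ and $2|\Theta|\leq16.5$.
\end{proof}

\begin{definition}
Let $\Phi_1$ be a wall and let $\Phi_2,\Phi_3$ be bands, with parameters $\xi=(\theta_1,s_2,\theta_2,s_3,\theta_3,\lambda)$. Denote their tensions by $\cT_i$ and put $\cT=\cT_1+\cT_2+\cT_3$. Given an integer $N$, we call $\xi$ \emph{matched} if
\begin{equation}\label{match}
a_2^-=a_1^+,\quad b_2^-=b_1^++2N\lambda,\qquad a_3^-=a_2^+,\quad b_3^-=b_2^++4\lambda .
\end{equation}
The function $\cE$ always refers to $\Phi_3$.
\end{definition}

\begin{proposition}\label{par}
For every large $N$ there is a matched $\xi_*$ with $\cT=\cE=0$. Near $\xi_*$ the matched parameters form a surface on which $(\cT,\cE)$ are coordinates. At $\xi_*$ we have $\theta_1<0$ and, as $N\to\infty$,
\[
\lambda\sim\frac1{2N},\quad s_2\sim2\sqrt2\lambda^2,\quad\theta_2\sim4\sqrt2\lambda^2,\quad2-\frac{s_3}{2\lambda}\sim\sqrt{18}\,\lambda,\quad\theta_3\sim-8\lambda^3 .
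\]
\end{proposition}
\begin{proof}
The first condition in \eqref{match} defines $\theta_1$. Write $s_2=\lambda^2S$, $\theta_2=\lambda^2T$, $s_3=2\kappa\lambda$ and $\theta_3=\lambda^3\Theta$. By \eqref{band} and \eqref{walldata}, the last two conditions in \eqref{match} and the conditions $\cT=\cE=0$ become
\begin{align*}
-2\kappa\Theta&=\tfrac12T^2+ST+O(\lambda^2),&2\kappa&=4-\lambda(S+T)+O(\lambda^2),\\
ST-\tfrac12T^2&=O(\lambda^2),&\Theta+\tfrac83(\kappa^2-1)&=O(\lambda),
\end{align*}
with smooth remainders. At $\lambda=0$ they have the nondegenerate solution
\[
(S,T,\kappa,\Theta)=(2\sqrt2,\,4\sqrt2,\,2,\,-8).
\]
So we obtain a smooth curve of solutions, parametrized by $\lambda$. The remaining condition is $N=(1+s_2)e^{-\theta_2}/(2\lambda)$. Along the curve, its right side has nonzero derivative and tends to infinity as $\lambda\to0$. Hence for large $N$ the six equations have a nondegenerate solution. Finally $\cT_1=-\cT_2-\cT_3>0$, so $\theta_1<0$.
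\end{proof}

From now on $N$ is large, and $\cL_i$ is the linearization at $\Phi_i$ for $\xi=\xi_*$. At this parameter put
\[
\sigma=\tfrac12s_2,\qquad\gamma=\tfrac34\lambda,\qquad\sigma_\infty^2=\tfrac14\big(1-(a_3^+)^2\big).
\]
Then $\sigma\leq\gamma/30$ and $\sigma_\infty^2\sim16\lambda^4>0$. Consider the four ends that occur in \eqref{match}. At each of them exactly one of the numbers $\sigma_m$ equals $\sigma$, and all the others exceed $\gamma$. The exceptional index is $m=N$ for $\Phi_1$, $m=0$ for $\Phi_2$ and $m=-2$ for $\Phi_3$. At the remaining end of $\Phi_3$ we have $\sigma_m\geq\sigma_\infty$ and $\sigma_{\pm1}>\gamma$.

\begin{lemma}\label{ker}
\begin{itemize}
\item[{\bf(i)}] Each $\cL_i$ is invertible on bounded variations of any mode $m\geq1$, except for $\cL_3$ in mode $1$. There the kernel is spanned by one element $K=O(e^{-\gamma|y|})$.
\item[{\bf(ii)}] Let $\dot u_K$ be the variation of $u$ along $K$. There is $Z_4=\zeta(y)\cos X$, with $\zeta\in C_c^\infty$, such that $\int Z_4\dot u_K\neq0$. For it, $Z_4f_3$ is not in the range of $\cL_3$.
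\item[{\bf(iii)}] For $\eta\in\R^2$ let $\xi_\e$ be the matched parameter with $(\cT,\cE)=\e\eta$. Let $\cL_3'$ be the derivative of $\cL_3(\xi_\e)$ at $\e=0$, in the variables $(y,X)$. Then
\[
\cL_3W+\cL_3'K=cZ_4f_3
\]
has a bounded solution of mode $1$ exactly when $c=c_*\eta_2$, for some constant $c_*\neq0$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf(i)} The index is zero, so by Lemma \ref{iso} it suffices to study \eqref{Dm} for $m\neq0$. For $\Phi_3$ we apply Lemma \ref{spec}.

For $\Phi_2$ we have $b=O(\lambda^2)$, $\alpha=O(\lambda^4)$ and $\beta=-1+o(1)$. A decaying solution, with $\psi=\Psi^2$, satisfies
\[
\int|\beta|^{-1}(\psi'+B\psi)^2=\int\alpha\psi^2 .
\]
But $\int(\psi'+B\psi)\psi=\int B\psi^2$ gives $\|\psi'+B\psi\|_2\geq\frac\lambda2\|\psi\|_2$. So the solution is zero.

For the wall put $\mu=m\lambda$, $M=(3u-1)/2$, $v=\Psi^1-\Psi^2$ and $\tilde v=\Psi^1+\Psi^2$. Since $b=-a$, system \eqref{Dm} becomes $v'+Mv=\mu\tilde v$ and $\tilde v'-M\tilde v=(\mu-a)v$. Hence
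\begin{equation}\label{wallode}
v''=\big(\tfrac14+\tfrac34u^2+\mu^2-\mu a\big)v .
\end{equation}
As $0<a<1$, the coefficient is positive. So a bounded solution vanishes.

{\bf(ii)} If $\dot u_K=0$, then the linearization of \eqref{unit} and the maximum principle give $\dot a_K=0$, and so $K=0$. Therefore $Z_4$ exists. Suppose that $\cL_3W=Z_4f_3$ with $W$ bounded of mode $1$. Then $\dot e=0$ by Lemma \ref{poh}. System \eqref{EL} is the Euler--Lagrange system of $\int(|D\phi|^2+\frac14uhk+aF)$, so its linearization is symmetric. Pairing with $K$ gives $\int Z_4\dot u_K=0$, a contradiction.

{\bf(iii)} By {\bf(i)} and {\bf(ii)}, the equation is solvable for exactly one $c$, which is linear in $\eta$. It suffices to show that $c=0$ implies $\eta_2=0$. If $c=0$, then $W$ decays exponentially and $\cL_3(\xi_\e)(K+\e W)=O(\e^2)$. By Remark \ref{jets}, the corresponding $\dot\Psi$ solves \eqref{Dm} up to $O(\e^2)$ in $H^1$. Its component $m=-1$ is nonzero at $\e=0$. So the self-adjoint operator $H_{-1}$ has spectrum within $O(\e^2)$ of zero. Thus $\cE(\xi_\e)=O(\e^2)$, that is, $\eta_2=0$.
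\end{proof}

The last two lemmas of this section determine the forces between the rings. In both, existence, uniqueness and the form of the expansion follow from Lemma \ref{ker}{\bf(i)} and variation of constants.

\begin{lemma}\label{wall}
The equation $\cL_1W=0$ has a unique solution of mode $N$ for which $W-(e^{\sigma y+iNX},0,0,0)$ is bounded. The coefficient of $e^{iNX}$ in $\dot\phi$ is
\[
g=e^{\sigma y}+\cR_1e^{-\sigma y}+O(e^{-\gamma y})\qquad(y\to+\infty),
\]
and $\cR_1>0$.
\end{lemma}
\begin{proof}
Put $\mu=N\lambda$ and $a_0=e^{\theta_1}<1$, so that $\sigma^2=\frac14+\mu^2-\mu a_0$. Let $v$ be the coefficient of $e^{iNX}$ in $\dot\Psi^1-\dot\Psi^2$. Since $(1+\tau)/(1-\tau)=a_0$, the definition of $\Psi$ gives
\[
v=(1-\tau)\big((a_0\mu-\tfrac12)g-g'\big)+O(e^{-\gamma y}).
\]
This expansion may be differentiated. As $(a_0\mu-\frac12)^2-\sigma^2=-\mu^2(1-a_0^2)\neq0$, we find that $v\not\equiv0$ and
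\[
\lim_{y\to+\infty}(v'^2-\sigma^2v^2)=4\sigma^2(1-\tau)^2\mu^2(1-a_0^2)\,\cR_1 .
\]
On the other hand, \eqref{wallode} reads $v''=(\sigma^2+\frac34u^2+\mu a_0u)v$, and $v$ decays at $-\infty$. So $v^2$ is increasing, and
\[
(v'^2-\sigma^2v^2)'=\big(\tfrac34u^2+\mu a_0u\big)(v^2)'>0 .
\]
Hence the limit is positive.
\end{proof}

\begin{lemma}\label{harm}
Let $\mathcal N$ be the mode $2$ part of $\frac12\cF''(\Phi_3)(K,K)$. For $p,q\in\R$, the equation $\cL_3W+p^2\mathcal N=0$ has a unique solution of mode $2$ for which $W-(qe^{-\sigma y-2iX},0,0,0)$ is bounded. The coefficient of $e^{-2iX}$ in $\dot\phi$ is
\[
qe^{-\sigma y}+(\cR_3q+\nu p^2)e^{\sigma y}+O(e^{\gamma y})\qquad(y\to-\infty),
\]
with real constants $\cR_3,\nu$. If $N$ is large, then $\nu\neq0$.
\end{lemma}
\begin{proof}
Assume by contradiction that $\nu=0$ along a sequence $N\to\infty$.

\emph{Step 1: a closed first order system.} Let $W_2$ be the solution for $q=0$, $p=1$. Let $W_0$ be any solution of the mode $0$ part of $\cL_3W=-\frac12\cF''(K,K)$, which is an ordinary differential equation. The field
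\[
\Phi_3+pK+p^2(W_0+W_2)
\]
solves $\cF=O(p^3)$ locally. By Remark \ref{jets} it has $e=0$, and its residual $\Psi$ solves \eqref{dirac} up to $O(p^3)$.

For a quantity $G$ built from this field, let $G^{(\ell)}(y)$ be the coefficient of $p^\ell e^{-i\ell X}$, and put $[G]=\sum_{\ell=0}^2G^{(\ell)}p^\ell e^{-i\ell X}$. Only indices $|m|\leq\ell$ occur at order $p^\ell$. So $[\,\cdot\,]$ is multiplicative modulo $p^3$, and it does not involve $W_0$.

The residual $\Psi$ vanishes at order $p^0$. At order $p$ it contains only $e^{-iX}$. Hence the coefficient of $p^2e^{2iX}$ in $\Psi$ is a bounded solution of the homogeneous system \eqref{Dm} with $m=2$. By Lemma \ref{spec} it vanishes. Thus $[\bar\Psi]=0$, and the conjugate of \eqref{res} gives, modulo $p^3$,
\begin{equation}\label{half}
\partial_-[h]=-\tau[u][k],\qquad\tau\partial_+[k]=-[u][h].
\end{equation}

\emph{Step 2: an integral identity.} Let $y\to-\infty$. Since $\nu=0$, the $\phi$-components of $K$ and $W_2$ are $O(e^{\gamma y})$, together with their derivatives. The coefficient of $e^{iX}$ in the $\phi$-component of $K$ is even $O(f_3)$, because its equation has a source $O(f_3)$ and exponent $\sigma_1\sim3\lambda$. Therefore $u^{(\ell)}$ and $j^{(\ell)}$ are $O(f_3e^{\gamma y})$ for $\ell=1,2$. Using $\partial_xa=2j_1$ we get
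\begin{equation}\label{fast}
h^{(\ell)},\,k^{(\ell)}=O(e^{5\lambda y/2})\qquad(y\to-\infty,\ \ell=1,2).
\end{equation}
These functions are also bounded as $y\to+\infty$.

By \eqref{half}, $\partial_-[h^2]=\tau^2\partial_+[k^2]$. On $G^{(2)}$ the operators $\partial_\pm$ act as $\partial_y\pm2\lambda$. Multiply this equation and the first one in \eqref{half} by $e^{-2\lambda y}$ and integrate. By \eqref{fast} there are no boundary terms, so
\[
\int e^{-2\lambda y}(k^2)^{(2)}dy=\int e^{-2\lambda y}(uk)^{(2)}dy=0 .
\]
Since $\frac14k^2-uk=(1+\frac h2)^2-u^2$, we obtain
\begin{equation}\label{ident}
\int e^{-2\lambda y}\big(h+\tfrac14h^2-u^2\big)^{(2)}dy=0 .
\end{equation}

\emph{Step 3: the limit.} Put $Y=\lambda y$, $[u]=\lambda^2U$ and $[h]=\tau\lambda H$, and note that $\tau/\lambda^3\to-4$. In the variables $(Y,X)$, system \eqref{half} is
\[
\partial_-H=U(2-2\lambda^2U+\tau\lambda H),\qquad\partial_+\Big(U-\frac\tau{2\lambda}H\Big)=-\frac12UH .
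\]
This is a regular perturbation of
\begin{equation}\label{lim}
\partial_-H=2U,\qquad\partial_+U=-\tfrac12UH .
\end{equation}
Uniformly in $Y$ we have $H^{(0)}\to8\tanh2Y$ and $U^{(0)}\to8\sech^22Y$.

The pair $(H^{(\ell)},U^{(\ell)})$ solves a linear $2\times2$ system. It is homogeneous for $\ell=1$. For $\ell=2$ its source is quadratic in the first pair. The limiting exponents are $\ell,\,4-\ell$ at $-\infty$, and $\ell,\,-4-\ell$ at $+\infty$. Hence condition \eqref{fast} determines the first pair up to a factor, and then the second pair uniquely.

Apply the stability of dichotomies on $Y\leq0$ with the weight $e^{5Y/2}$, and on $Y\geq0$ without weight. After a suitable normalization of $K$, both pairs are bounded by $C\min(1,e^{5Y/2})$, uniformly in $N$. They converge to the corresponding solutions for \eqref{lim}.

These solutions are explicit. Put $v=e^{4Y}$ and $z=pe^{-Y-iX}$. The functions
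\[
H=8-\frac{16}{1+v+vz},\qquad U=\frac{32v(1+z/2)}{(1+v+vz)^2}
\]
solve \eqref{lim}, and their coefficients have the required decay. Dividing \eqref{ident} by $-\lambda^4$ and passing to the limit, we find
\begin{align*}
0&=\int e^{-2Y}(4H+U^2)^{(2)}dY\\
&=\frac14\int_0^\infty\Big(-\frac{64}{(1+v)^3}+\frac{256}{(1+v)^4}-\frac{4096\,v}{(1+v)^5}+\frac{10240\,v^2}{(1+v)^6}\Big)dv=\frac{40}3 .
\end{align*}
This contradiction completes the proof.
\end{proof}

\section{The construction of the solutions}\label{glue}
\subsection{Notations in the present section}
Fix $N$ so large that all the results above hold. From now on constants may depend on $N$, but not on $n$. Let $\lambda_*$ be the value of $\lambda$ at $\xi_*$, and put $\e=(\lambda_*/n)^{1/4}$.

The free parameters are $\eta\in\R^2$, $p>0$, and two numbers $q_1,q_3$ having the sign of $\nu$. They range over a compact set. We use the profiles with the matched parameter $\xi_\e$, for which $(\cT,\cE)=\e\eta$. The quantities $\sigma,\gamma,\sigma_\infty$ and $K$ remain those at $\xi_*$.

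Put $R=R_2=n/\lambda$, so that $R\e^4\to1$. Define $R_1<R<R_3$ by
\[
f_2(R_i-R)=\e^2|q_i|,\qquad i=1,3 .
\]
Then $|R_i-R|=2|\log\e|/\sigma+O(1)$. Below, the $i$-th profile is evaluated at $r-R_i$, and $K=(K_\phi,K_A,K_a,0)$ at $r-R_3$. Let $\chi(r)$ be a cutoff equal to $1$ on $[R_1,R_3]$, with transitions of a fixed shape on the two adjacent unit intervals. For $r\geq R/2$ define $\Phi^0=(\phi^0,A^0,a^0,0)$ by
\begin{align*}
\phi^0&=f_1+(\operatorname{sgn}\nu)\chi f_2e^{iNX}+(f_3+\e pK_\phi)e^{i(N+2)X},\\
(A^0_y,A^0_x)&=\Big(0,\ \frac R{2r}\sum_{i=1}^3(b_i^--b_i)\Big)+\e pK_A,\\
a^0&=\sum_{i=1}^3(a_i-a_i^-)+\e pK_a .
\end{align*}
On $R/4\leq r\leq R/2$ we interpolate smoothly to the vacuum $(1,0,0,0)$, and we keep that value for $r\leq R/4$.

Put $N_1=0$, $N_2=N$ and $N_3=N+2$. Near the circle $r=R_i$, which we call ring $i$, we multiply $\phi$ by $e^{-iN_iX}$ and subtract $N_in/r$ from $A_x$. This gauge transformation commutes with $\cF$. By \eqref{match}, it makes $\Phi^0$ converge locally to $\Phi_i$.

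Fix $0<\delta<\frac12\min(\sigma,\sigma_\infty)$ and define the weights
\[
\mathsf w=\sum_ie^{-\delta|r-R_i|},\qquad\mathsf w_0=\min\big(1,e^{\delta(r-R_1)}\big).
\]
The norm of $C^{l,1/2}_{\mathsf w}$ is the supremum, over unit discs, of the H\"older norm divided by the weight at the center. Write $\|\cdot\|_*$ for the norm of $C^{0,1/2}_{\mathsf w}$, and put
\[
\|W\|=\|\dot\phi\|_{C^{2,1/2}_{\mathsf w}}+\|(\dot A,\dot a,\dot e)\|_{C^{1,1/2}_{\mathsf w_0}}+\|\partial_-(\dot A_1+i\dot A_2)\|_*+\|\partial_+(\dot a+i\dot e)\|_* .
\]

Finally, fix a nonzero $Z\geq0$ in $C_c^\infty(0,1)$. On its support every profile has $u'<0$. Put $Z_i=Z(r-R_i)$ for $i=1,2,3$, and center $Z_4$ at $R_3$. We shall impose the conditions
\begin{equation}\label{constr}
\langle\dot a\rangle(R_1)=0,\qquad\int\big\langle Z_i\re(\overline{\phi^0}\dot\phi)\big\rangle dr=0\quad(1\leq i\leq4).
\end{equation}

\subsection{The reduction to four equations}

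\begin{lemma}\label{proj}
For large $n$ there exist $W$ and $c\in\R^4$, continuous in the parameters, with $\|W\|+|c|\leq C\e^2$, such that $\Phi=\Phi^0+W$ satisfies
\[
\cF(\Phi)=V\phi,\qquad V=\sum_{i=1}^4c_iZ_i,\qquad e=0 .
\]
\end{lemma}
\begin{proof}
We first check that $\|\cF(\Phi^0)\|_*\leq C\e^2$. Each profile solves the equations on the cylinder, and $\cL_3K=0$. So the error consists of the following terms.
\begin{itemize}
\item The change from the cylinder to polar coordinates gives a factor $O((1+|r-R|)/R)$. It multiplies functions which decay away from the rings at a rate larger than $\delta$. These terms are $O(\e^4|\log\e|\,\mathsf w)$.
\item The interaction of ring $2$ with ring $i\in\{1,3\}$, including the effect of $\chi$, is $O(\e^2e^{-\gamma|r-R_i|/2})$. The interaction of rings $1$ and $3$, and the error of interpolation, are smaller.
\item The terms quadratic in $\e pK$, and the term $\e p\,\cL_3(\xi_\e)K$, are $O(\e^2e^{-\gamma|r-R_3|})$.
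\end{itemize}

Next, $(|\phi^0|+|\nabla\phi^0|)\mathsf w_0\leq C\mathsf w$, and the same holds for the local H\"older norms. Every nonlinear term of $\cF$ contains a factor $\phi$ or $\nabla\phi$. Hence the nonlinear remainder of $\cF(\Phi^0+W)-V\phi$ has Lipschitz constant $O(\varrho)$ on the ball $\|W\|+|c|\leq\varrho\leq1$. Lemma \ref{lin} from the Appendix and the contraction principle now give $(W,c)$, subject to \eqref{constr}, and its continuity.

By Lemma \ref{poh}, $e$ is harmonic. It is bounded and odd, so it vanishes.
\end{proof}

Put $L=3|\log\e|/\gamma$, $r_1=R_1+L$ and $r_3=R_3-L$. Then $e^{-\gamma L}=\e^3$, $e^{\sigma L}\leq\e^{-1/10}$ and $\mathsf w(r_i)\to0$. For the field of Lemma \ref{proj} define
\begin{align*}
G_1&=\int_0^{r_1}\frac rR\langle uhk\rangle dr+\frac2RP(r_1),&G_2&=\frac1\e\int_0^\infty\frac rR\langle uhk\rangle dr,\\
G_3&=\int_{r_3}^\infty\frac rR\langle uhk\rangle dr-\frac2RP(r_3),&G_4&=\frac{c_4}{\e^2}.
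\end{align*}

\begin{lemma}\label{red}
As $n\to\infty$, uniformly in the parameters,
\begin{align*}
G_1&\to\cT_1-8\sigma^2\cR_1q_1^2,&G_2&\to\eta_1,\\
G_3&\to\cT_3+8\sigma^2q_3(\cR_3q_3+\nu p^2),&G_4&\to c_*p\,\eta_2,
\end{align*}
where the tensions are taken at $\xi_*$.
\end{lemma}
\begin{proof}
It is enough to consider convergent sequences of parameters, and we pass to subsequences freely.

The integrals in $G_1$ and $G_3$ tend to $\cT_1$ and $\cT_3$. The term linear in $\e pK$ has zero mean over $X$. So the integral in $G_2$ equals $\cT(\xi_\e)+O(\e^2)$, and $G_2\to\eta_1$.

Near ring $3$, in its gauge, $\e^{-2}(\Phi-\Phi_3(\xi_\e)-\e pK)$ converges locally to some $\widehat W$, and $\e^{-2}c\to\hat c$. The difference $\widehat W-(q_3e^{-\sigma y-2iX},0,0,0)$ is bounded, and
\[
\cL_3\widehat W+p\,\cL_3'K+\tfrac12p^2\cF''(K,K)=(\hat c_3Z_3+\hat c_4Z_4)f_3 .
\]
Mode $1$ and Lemma \ref{ker}{\bf(iii)} give $\hat c_4=c_*p\,\eta_2$. Mode $2$ is the solution of Lemma \ref{harm} with $q=q_3$. In the same way, near ring $1$ the mode $N$ part of the limit of $\e^{-2}(\Phi-\Phi_1(\xi_\e))$ is $q_1$ times the solution of Lemma \ref{wall}.

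It remains to evaluate $P(r_i)$ for $i=1,3$. Let $z=|r-R_i|\in[0,L]$, on the side facing ring $2$. Let $g(z)$ be the coefficient of $e^{iNX}$ in $\phi$, in the original gauge. We have shown that $\e^{-2}g$ converges in $C^1_{\rm loc}$ to a function of the form
\[
q_ie^{\sigma z}+d_ie^{-\sigma z}+O(e^{-\gamma z}),\qquad d_1=\cR_1q_1,\quad d_3=\cR_3q_3+\nu p^2 .
\]

Expand the first row of $\cF$ about the constant state between the two rings. On $g$ its linear part is $\partial_z^2-\sigma^2$, up to coefficients of size $O(\e)$. The field differs from the constant state by three terms: the $i$-th profile, contributing $O(e^{-\gamma z})$; the term $\e pK$, if $i=3$; and a remainder $O(\e^2e^{\sigma z})$. The contributions of order $1$ and $\e$ do not contain $e^{iNX}$. Hence
\[
g''-\sigma^2g=O\big(\e^2e^{(\sigma-\gamma)z}+\e^3e^{\sigma z}\big)\quad\text{on }[0,L].
\]
So the derivatives of the two functions $\e^{-2}e^{\mp\sigma z}(g'\pm\sigma g)$ are bounded by
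\[
Ce^{(2\sigma-\gamma)z}+C\e e^{2\sigma z}.
\]
The first term is integrable, and the integral of the second over $[0,L]$ tends to zero. Therefore the values of these functions at $z=L$ tend to $2\sigma q_i$ and $-2\sigma d_i$.

At $z=L$, the part of $\phi$ orthogonal to $e^{iNX}$ is $o(\e^2)$ in $C^1$, and $|g|+|g'|\leq C\e^{19/10}$. Moreover $(A,a)$ differs by $O(\e)$ from the constant state at $\xi_*$. Consequently
\[
r_i^{-2}P(r_i)=g'^2-\sigma^2g^2+o(\e^4)=-4\sigma^2q_id_i\,\e^4+o(\e^4).
\]
Since $R\e^4\to1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Recall that $\cT_1>0$, $\cT_3<0$, $\cR_1>0$ and $\nu\neq0$. Fix $q_3$, with the sign of $\nu$, so small that $\cT_3+8\sigma^2\cR_3q_3^2<0$. As a function of $(\eta,q_1,p)$, the limit in Lemma \ref{red} then has a nondegenerate zero with $\eta=0$, $q_1\nu>0$ and $p>0$. By the stability of the Brouwer degree, for every large $n$ there are parameters with $G_1=G_2=G_3=G_4=0$.

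For these parameters $c_4=0$. Integrate \eqref{pohid} over $(0,r_1)$, $(r_3,\infty)$ and $(0,\infty)$. Since $P$ vanishes at $0$ and at infinity, we obtain in turn, for $i=1,3,2$,
\[
c_i\int r^2Z_i\langle\partial_ru\rangle dr=0 .
\]
The integrals are negative for large $n$. So $V=0$, and $\Phi$ solves \eqref{EL}. It is smooth by elliptic regularity, and {\bf(1)} follows from $\|W\|<\infty$.

On the circle $r=R_1$ we have $u\to\frac12$ and $a\to\frac12e^{\theta_1}\neq\pm\frac12$ as $n\to\infty$. This proves {\bf(2)}.

On each profile $|D_+\phi|+|h|\leq C|\theta_i|$, with an absolute constant $C$. The same bound holds for $\Phi$, with $\max|\theta_i|$, up to an error that tends to zero as $n\to\infty$. All the $\theta_i$ tend to zero as $N\to\infty$. So {\bf(3)} holds if $N$ was fixed large enough.

Finally, $E/(2\pi R)$ tends to the sum of the energies per unit length of the three profiles, which is positive.
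\end{proof}

\appendix
\section{Appendix}
\begin{lemma}\label{lin}
For large $n$, and for every symmetric right-hand side $G$ with $\|G\|_*<\infty$, the problem
\[
\cF'(\Phi^0)W-\sum_{i=1}^4c_iZ_i\phi^0=G
\]
has a unique solution satisfying \eqref{constr}. Moreover $\|W\|+|c|\leq C\|G\|_*$.
\end{lemma}
\begin{proof}
For fixed $n$, the map
\[
W\mapsto\Big(\Delta\dot\phi-\tfrac14\big(1-(a_3^+)^2\big)\dot\phi,\ \ \partial_-(\dot A_1+i\dot A_2),\ \ \partial_+(\dot a+i\dot e),\ \ \langle\dot a\rangle(R_1)\Big)
\]
is an isomorphism in the symmetric class. This follows from $\delta<\sigma_\infty/2$, the Cauchy transform and Liouville's theorem. The remaining terms are compact, and there are four further unknowns and four further conditions. So the problem has index zero, and it suffices to prove the estimate.

Suppose that the estimate fails along a sequence $n\to\infty$. By the Schauder estimates we may assume that $\|G\|_*\to0$, that $\|W\|\leq C$, and that
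\begin{equation}\label{norm}
|c|+\sup\frac{|\dot\phi|}{\mathsf w}+\sup\frac{|(\dot A,\dot a,\dot e)|}{\mathsf w_0}=1 .
\end{equation}

\emph{Near the rings.} Along a subsequence, $c$ converges, and near ring $i$ the variation $W$ converges to a bounded solution of the corresponding problem for $\cL_i$. By Lemma \ref{ker} and \eqref{constr}, $c_4\to0$ and all the modes $m\geq1$ of these limits vanish. By Lemma \ref{zero}, $c_1\to0$ and the limit at ring $1$ is zero.

The bound on $\|W\|$ gives
\begin{equation}\label{means}
|\langle\dot a\rangle'|+r^{-1}|(r\langle\dot A_x\rangle)'|\leq C\mathsf w .
\end{equation}
So between $R_1+M$ and $R_2-M$ these means change by $O(e^{-\delta M})+o(1)$. Hence the limit at ring $2$ satisfies the condition at $-\infty$ in Lemma \ref{zero}. Thus it vanishes, and $c_2\to0$. The same argument then applies to ring $3$. By \eqref{means}, both means tend to zero uniformly for $r\geq R_1$.

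It remains to consider points whose distance from the rings tends to infinity. We center at such points, divide by the weight there, and pass to a limit on $\R^2$. The limit grows at most exponentially, with rate $\delta$.

\emph{In the central disc.} The limit solves the linearization at $(1,0,0,0)$. Then $\re\dot\phi$ and $\dot a$ solve $\Delta v=v$, so they vanish. The functions $\im\dot\phi$ and $\dot e$ are harmonic. They have zero mean over arcs of length $2\pi r/n\leq2\pi/\lambda$. If these lengths tend to zero, the two functions vanish in the limit. Otherwise they vanish by Fourier expansion, because $\delta<\lambda$. The third row of $\cF$ then gives $\dot A=0$.

\emph{The function $\dot\phi$ for $r>R_1$.} At the points considered, $(|\phi^0|+|\nabla\phi^0|)/\mathsf w\to0$. So the limit of $\dot\phi$ solves
\[
(\nabla-iA)^2v=\tfrac14(1-a^2)v
\]
with constant $A$ and $a$. Between the rings $v$ is periodic and all the exponents \eqref{exp} are at least $\sigma>\delta$. Outside ring $3$ the coefficient on the right is $\sigma_\infty^2>\delta^2$. In both cases $v=0$.

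\emph{The other components for $r>R_1$.} For $r\leq2R$, the limits of $\dot A_1-i\dot A_2$ and $\dot a+i\dot e$ are bounded entire functions, hence constants. They have zero mean, so they vanish. For $r\geq2R$, the $\partial_+$-derivatives of these two functions are bounded by $Ce^{-\delta(r-R_3)}$. Their Cauchy transforms therefore tend to zero uniformly. The maximum principle for bounded holomorphic functions on $\{r>2R\}$ shows that both functions tend to zero there as well.

Thus every term in \eqref{norm} tends to zero, a contradiction.
\end{proof}

\end{document}
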